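\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pr}{\mathfrak{p}}
\newcommand{\sch}{\mathsf{s}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Thermodynamics of multicomponent quantum gases]{Degenerate affine Hecke algebra and the thermodynamic Bethe ansatz for multicomponent quantum gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the pressure of the one dimensional quantum gas with repulsive delta function interactions and any number of fermionic and bosonic components. At all couplings, temperatures and chemical potentials it is given by the nested thermodynamic Bethe ansatz equations. This proves the formula of Lai and Takahashi for the Gaudin-Yang model, and its analogues for multicomponent Fermi gases, Bose gases and mixtures. The string hypothesis is not used. We sum the Mayer series by means of the integral-reflection operators of the degenerate affine Hecke algebra, and continue analytically in the fugacity.
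\end{abstract}

\maketitle

\section{Introduction}

The degenerate affine Hecke algebra governs the eigenfunctions of the quantum Hamiltonian
\begin{equation}\label{H}
H_N=-\Delta+2c\sum_{1\leq j<k\leq N}\delta(x_j-x_k),
\end{equation}
see \cite{GS,G,HO}. Emsiz, Opdam and Stokman \cite{EOS} showed that it does so for particles with arbitrary spin, the spin being a module over the (affine) Weyl group which can be chosen freely. They used this to derive Bethe ansatz equations for a fixed number of particles. In this paper we apply their idea to the thermodynamic limit, and compute the equation of state of all the multicomponent gases with Hamiltonian \eqref{H} and $c>0$.

For the spinless Bose gas \cite{LL} the equation of state was found by Yang and Yang \cite{YY} and proved by Dorlas, Lewis and Pul\'e \cite{DLP}. With spin one needs the nested Bethe ansatz \cite{Y,Ga,Su}, whose auxiliary roots are complex. Under the hypothesis that these roots form strings, an equation of state was proposed in 1971 by Lai \cite{L1} and Takahashi \cite{T} for spin $\frac12$ fermions. Versions for mixtures \cite{L2}, higher spin \cite{Sc} and bosons \cite{GLYZ} followed. The string hypothesis has known exceptions \cite{EKS}, and we are not aware of a proof of these formulas in the literature. We refer to \cite{GGKS} for a survey of the rigorous thermodynamics of integrable models and a high temperature theorem for the XXZ chain, and to \cite{ARS} for rigorous results on the ground state of the dilute Fermi gas.

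Let us describe our result first for spin $\frac12$ fermions, with inverse temperature $\beta$ and chemical potentials $\mu\pm h$. Put
\begin{equation}\label{kernels}
\sigma(u)=\frac{1}{2c\cosh(\pi u/c)},\qquad
K_s(u)=\frac{1}{2\pi}\,\frac{sc}{u^2+s^2c^2/4}\quad (s\geq 1).
\end{equation}
The Lai-Takahashi equations for a real function $\kappa$ and positive functions $\eta_1,\eta_2,\ldots$ on $\R$ are
\begin{equation}\label{LT}
\begin{split}
\beta\kappa&=\beta(u^2-\mu)-\sigma*K_1*\ell-\sigma*\log(1+\eta_1),\\
\log\eta_1&=\sigma*\log(1+\eta_2)-\sigma*\ell,\\
\log\eta_s&=\sigma*\log\bigl((1+\eta_{s-1})(1+\eta_{s+1})\bigr),\qquad s\geq 2,
\end{split}
\end{equation}
where $\ell=\log(1+e^{-\beta\kappa})$. Write $\eta_s^0=\sinh(s\beta h)\sinh((s+2)\beta h)/\sinh^2(\beta h)$, to be read as $s(s+2)$ if $h=0$.

\begin{thm}\label{introTHM}
Let $c,\beta>0$ and $\mu,h\in\R$.
\begin{enumerate}
\item[{\bf (i)}] The system \eqref{LT} has a unique continuous solution for which $\kappa-u^2$ and the $\log(\eta_s/\eta_s^0)$ are bounded, uniformly in $s$.
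\item[{\bf (ii)}] The pressure of the spin $\frac12$ Fermi gas equals $\frac{1}{2\pi\beta}\int_\R\log(1+e^{-\beta\kappa(u)})\,du$.
\end{enumerate}
\end{thm}

Our main result, Theorem \ref{main}, is the corresponding statement for $n$ fermionic and $m$ bosonic components. The unknown functions are then labelled by the rectangular partitions in the $(n,m)$-hook, see Definition \ref{TBAdef}.

The proof does not involve Bethe roots. We multiply all fugacities by $t$, and show that the predicted pressure (Section \ref{secTBA}) and the true pressure (Section \ref{secP}) are analytic in $t\in[0,\infty)$. It then suffices to compare their Taylor series at $t=0$. Here the method of \cite{EOS} is used in three steps.
\begin{enumerate}
\item[{\bf (i)}] Integral-reflection operators propagate a plane wave from one chamber to an eigenfunction of $H_N$ without any symmetry. These eigenfunctions give the heat kernel, and they satisfy a factorized Cauchy identity on the half line.
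\item[{\bf (ii)}] The spin module is inserted afterwards, through the action of the Hecke algebra on the spectral parameter. For $r$ fermionic components this sums the Mayer series in terms of $r$ unknown functions (Section \ref{secH}).
\item[{\bf (iii)}] Only the character of the spin module matters. Letting $r$ vary we obtain identities of symmetric functions, and these specialize to every Bose-Fermi mixture (Section \ref{secE}).
\end{enumerate}
For scalar scattering the link between Mayer series, trees and the thermodynamic Bethe ansatz is known \cite{KW,KSV}. The lack of such an expansion for nondiagonal scattering is pointed out in \cite{V}. Other ideas that we borrow are credited in the remarks below. We do not treat attractive interactions.

\section{Notations}

\subsection{The gas}
We fix $c,\beta>0$, integers $n,m\geq 0$ with $n+m\geq 1$, and positive fugacities $z_1,\ldots,z_n,y_1,\ldots,y_m$. Let $\mathbf{z}$ be the diagonal operator on $\C^{n+m}$ with these entries. The standard basis vectors are called colours. The first $n$ colours are fermionic and the others bosonic. The group $S_N$ acts on $M_N=(\C^{n+m})^{\otimes N}$ by permuting the factors, with a sign for each exchange of two fermionic colours.

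We define $H_N$ by its quadratic form, either on $\R^N$ or on $(0,L)^N$ with Dirichlet boundary conditions. For $t\geq 0$ set
\[
Z_L(t)=\sum_{N\geq 0}t^N\operatorname{Tr}\Bigl(e^{-\beta H_N}\otimes\mathbf{z}^{\otimes N}\Bigm|\bigl(L^2((0,L)^N)\otimes M_N\bigr)^{S_N}\Bigr)
\]
and $\pr(t)=\lim_{L\to\infty}L^{-1}\log Z_L(t)$. The limit exists by Lemma \ref{stable}. The pressure of the gas is $\pr(1)/\beta$.

\subsection{Symmetric functions}
Let $\Lambda$ be the complex algebra of symmetric functions \cite{M}, with power sums $p_k$ and complete symmetric functions $h_k$ ($h_k=0$ for $k<0$). For a finite sequence $\nu$ of nonnegative integers put $\sch_\nu=\det(h_{\nu_j-j+k})_{j,k}$. For partitions these are the Schur functions. Define an algebra homomorphism $\rho:\Lambda\to\C$ by
\[
\rho(p_k)=\sum_jz_j^k+(-1)^{k-1}\sum_jy_j^k.
\]
The trace of $w\mathbf{z}^{\otimes N}$ on $M_N$ ($w\in S_N$) is the product of $(-1)^{k-1}\rho(p_k)$ over the cycle lengths $k$ of $w$. For a partition $\nu$ one has $\rho(\sch_\nu)\geq 0$, with strict inequality if and only if $\nu_{n+1}\leq m$, see \cite{BR}. Hence the numbers $\chi_{a,s}=\rho(\sch_{(s^a)})$ with $a,s\geq 1$ are positive on the hook
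\[
\mathbb{H}=\{(a,s)\in\mathbb{Z}_{\geq 1}^2\mid a\leq n\text{ or }s\leq m\}
\]
and vanish off it. We have $\chi_{a,0}=\chi_{0,s}=1$, and the Desnanot-Jacobi identity gives
\begin{equation}\label{Qsystem}
\chi_{a,s}^2=\chi_{a,s-1}\chi_{a,s+1}+\chi_{a-1,s}\chi_{a+1,s},\qquad a,s\geq 1.
\end{equation}

\begin{lem}\label{Pieri}
For $a,s\geq 1$ and any partition $\nu$ we have $|\rho(\sch_{(s^a,\nu)})|\leq\chi_{a,s}\,\chi_{1,1}^{|\nu|}$.
\end{lem}
\begin{proof}
Write $\alpha=(s^a,\nu)$. Either $\sch_\alpha=0$ or $\sch_\alpha=\pm\sch_\lambda$ for a partition $\lambda$, where the $\lambda_j-j$ are the $\alpha_j-j$ in decreasing order. At least $a$ of these numbers are $\geq s-a$, so $\lambda\supseteq(s^a)$. By the Pieri rule $\sch_\lambda$ occurs in the Schur positive function $\sch_{(s^a)}p_1^{|\nu|}$.
\end{proof}

\subsection{Shifts and convolutions}
Let $\cW$ be the algebra of entire functions $\phi(u)=\int_\R e^{\I ux}\check\phi(x)dx$ with $e^{C|x|}\check\phi\in L^1(\R)$ for all $C$. It contains the function
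\[
f(u)=e^{-\beta u^2}.
\]
Restricting the integral to $\pm x>0$ gives a decomposition $\phi=\phi^++\phi^-$, and correspondingly $\cW=\cW^+\oplus\cW^-$. The subalgebras $\cW^\pm$ are stable under the shifts $\phi^{[k]}(u)=\phi(u+\I kc/2)$. If $\phi\in\cW^\pm$ then $\phi^{[\pm k]}$ is bounded on $\R$, uniformly in $k\geq 0$. The Fourier transforms of the kernels \eqref{kernels} are $1/(2\cosh(cx/2))$ and $e^{-sc|x|/2}$. Thus $\int\sigma=\frac12$, $\int K_s=1$, and
\begin{equation}\label{Fourier}
\sigma*(\phi^{[1]}+\phi^{[-1]})=\phi,\qquad K_s*\phi=(\phi^+)^{[s]}+(\phi^-)^{[-s]}\qquad(\phi\in\cW).
\end{equation}
Furthermore $K_s*K_{s'}=K_{s+s'}$ and $\sigma*(K_{s-1}+K_{s+1})=K_s$, where $K_0=\delta$.

\section{The thermodynamic Bethe ansatz equations}\label{secTBA}

\subsection{The fixed point problem}
\begin{defi}\label{TBAdef}
Let $t\geq 0$. A solution of the thermodynamic Bethe ansatz (TBA) equations consists of continuous functions $\ell$ and $T_{a,s}>0$ \textup{(}$(a,s)\in\mathbb{H}$\textup{)} on $\R$ such that $\log(T_{a,s}/\chi_{a,s})$ is bounded uniformly in $(a,s)$, and
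\begin{equation}\label{TBA}
\begin{split}
\log T_{a,s}&=\sigma*\log\bigl(T_{a,s-1}T_{a,s+1}+T_{a-1,s}T_{a+1,s}\bigr),\qquad (a,s)\in\mathbb{H},\\
\ell&=\log(1+tfT_{1,1}).
\end{split}
\end{equation}
Here $T_{a,0}=1$, $T_{0,s}=\exp(K_s*\ell)$, and $T_{a,s}=0$ if $a>n$ and $s>m$.
\end{defi}
The more familiar forms of these equations are recovered in Subsection \ref{special}.

Let $\cB$ be the Banach space of uniformly bounded families $\tau=(\tau_v)$ of Borel functions on $\R$, indexed by $v\in\mathbb{H}\cup\{\circ\}$. For $\tau\in\cB$ we always put $\tau_{a,0}=0$ and $\tau_{0,s}=K_s*\tau_\circ$. Let $\gamma_{a,s}=\chi_{a-1,s}\chi_{a+1,s}/\chi_{a,s}^2$, which lies in $[0,1]$ by \eqref{Qsystem}. In terms of $\tau_\circ=\ell$ and $\tau_{a,s}=\log(T_{a,s}/\chi_{a,s})$ the system \eqref{TBA} reads $\tau=\Phi_t(\tau)$, where
\begin{equation*}
\begin{split}
\Phi_t(\tau)_\circ&=\log\bigl(1+t\chi_{1,1}fe^{\tau_{1,1}}\bigr),\\
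\Phi_t(\tau)_{a,s}&=\sigma*\log\bigl((1-\gamma_{a,s})e^{\tau_{a,s-1}+\tau_{a,s+1}}+\gamma_{a,s}e^{\tau_{a-1,s}+\tau_{a+1,s}}\bigr).
\end{split}
\end{equation*}
Terms involving an index with $a>n$ and $s>m$ have coefficient zero and are omitted. Real fixed points in $\cB$ are automatically continuous.

We call a linear operator $\cP$ on $\cB$ admissible if it has the form
\begin{equation*}
\begin{split}
(\cP\delta)_\circ&=\theta_\circ\,\delta_{1,1},\\
(\cP\delta)_{a,s}&=\sigma*\bigl((1-\theta_{a,s})(\delta_{a,s-1}+\delta_{a,s+1})+\theta_{a,s}(\delta_{a-1,s}+\delta_{a+1,s})\bigr)
\end{split}
\end{equation*}
with Borel functions $\theta_v:\R\to[0,1]$ such that $\|\theta_\circ\|_\infty<1$, and $\theta_{a,s}=\gamma_{a,s}$ whenever $\gamma_{a,s}\in\{0,1\}$. The derivative of $\Phi_t$ at a real $\tau\in\cB$ is admissible, and so is its average over a line segment.

\begin{lem}\label{maxprinciple}
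If $\cP$ is admissible and $\delta\in\cB$ satisfies $\delta=\cP\delta$, then $\delta=0$.
\end{lem}
\begin{proof}
Choose $C>0$ with $C>\|\theta_\circ\|_\infty(C+2)$. Put $w_\circ=C$ and $w_{a,s}=C+\sqrt a+\sqrt s$ for $a,s\geq 0$. If $\delta\neq 0$ then $\|\delta_v\|_\infty/w_v$ attains a positive maximum $A$ on $\mathbb{H}\cup\{\circ\}$, because $w_v\to\infty$. The bound $|\delta_{a,s}|\leq Aw_{a,s}$ also holds for $a=0$ and for $s=0$. The choice of $C$ and the strict concavity of the square root now give $\|(\cP\delta)_v\|_\infty<Aw_v$ for every $v$, a contradiction.
\end{proof}

\subsection{Existence, uniqueness and analyticity}
\begin{prop}\label{TBAprop}
For each $t\geq 0$ the TBA equations have a unique solution $\tau(t)$. The maps $t\mapsto\tau(t)\in\cB$ and $t\mapsto\int_\R\ell(u)du$ extend holomorphically to a neighborhood of every $t_0\geq 0$.
\end{prop}
\begin{proof}
Uniqueness follows by applying Lemma \ref{maxprinciple} to the difference of two solutions. Clearly $\tau(0)=0$. For $t>0$ put $\bar\tau_{a,s}=A$ and $\bar\tau_\circ=\log(1+t\chi_{1,1}fe^A)$. The function
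\[
K_1*\bar\tau_\circ-A=K_1*\log(e^{-A}+t\chi_{1,1}f)
\]
is a convolution of even functions that decrease in $|u|$, so it is maximal at $u=0$. Its value there tends to $-\infty$ as $A\to\infty$, since $\int u^2K_1(u)du=\infty$. For large $A$ we therefore have $K_s*\bar\tau_\circ\leq A$ for all $s\geq 1$, whence $\Phi_t(\bar\tau)\leq\bar\tau$. The map $\Phi_t$ preserves order and $\Phi_t(0)\geq 0$. Thus the iterates $\Phi_t^k(0)$ increase pointwise to a bounded fixed point.

Now fix $t_0\geq 0$, and let $\cP$ be the derivative of $\Phi_{t_0}$ at $\tau=\tau(t_0)$. Put $\varpi_\circ=1$ and $\varpi_{a,s}=\gamma_{a,s}(1-\gamma_{a,s})$. Since $\tau$ is bounded, $\theta_{a,s}(1-\theta_{a,s})$ lies between two fixed positive multiples of $\varpi_{a,s}$. Let $\cB_\varpi$ be the Banach space of $g\in\cB$ with $|g|\leq C\varpi$ for some $C$, normed by the least such $C$.

We first invert $1-\cP$ on $\cB_\varpi$. Consider the positive element $w\in\cB$ given by
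\[
w_\circ=C,\qquad w_{a,s}=C+n^2+m^2-(n-a)_+^2-(m-s)_+^2,
\]
where $C\geq 1+\|\theta_\circ\|_\infty(C+n^2+m^2)$. The expression for $w_{a,s}$ is concave in $a$ and in $s$, and it is $\geq C$ for $a=0$ and for $s=0$. At each point of $\mathbb{H}$ one of its two second differences is $\leq-1$. Hence
\[
(w-\cP w)_\circ\geq 1,\qquad (w-\cP w)_{a,s}\geq\sigma*\bigl(\theta_{a,s}(1-\theta_{a,s})\bigr).
\]
So $\varpi\leq C'(w-\cP w)$, and $\sum_{k\geq 0}\cP^k\varpi\leq C'w$ by the positivity of $\cP$. The pointwise convergent series $\mathcal{G}g=\sum_k\cP^kg$ thus defines a bounded operator $\mathcal{G}:\cB_\varpi\to\cB$ with $(1-\cP)\mathcal{G}g=g$.

Put $F(t,\delta)=\Phi_t(\tau+\delta)-\tau-\cP\delta$. Its $(a,s)$-component vanishes if $\varpi_{a,s}=0$. Otherwise it equals
\[
\sigma*\bigl(\log(1-\theta_{a,s}+\theta_{a,s}e^X)-\theta_{a,s}X\bigr),\qquad X=\delta_{a-1,s}+\delta_{a+1,s}-\delta_{a,s-1}-\delta_{a,s+1}.
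\]
The bracket is $O(\theta_{a,s}(1-\theta_{a,s})|X|^2)$, uniformly for small complex $X$. So $F$ is holomorphic near $(t_0,0)$ with values in $\cB_\varpi$, and both $F$ and its $\delta$-derivative vanish at $(t_0,0)$. By the implicit function theorem $\delta=\mathcal{G}F(t,\delta)$ has a holomorphic solution $\delta(t)$ near $t_0$, real for real $t$. Then $\tau+\delta(t)$ is a fixed point of $\Phi_t$, and it equals $\tau(t)$ for $t\geq 0$. The statement on $\int\ell$ follows from the second line of \eqref{TBA}, since $f$ is integrable.
\end{proof}

\section{Analyticity of the pressure}\label{secP}

\subsection{Path integrals}
A leg is a continuous path $\omega:[0,\beta]\to\R$. We write $|\omega|$ for the length of its range. Let $W_{x,x'}$ be the Wiener measure on legs from $x$ to $x'$, of total mass $(4\pi\beta)^{-1/2}e^{-(x-x')^2/4\beta}$. Let $U(\omega,\omega')=2c\int_0^\beta\delta(\omega(v)-\omega'(v))dv\geq 0$, the local time being defined as a lower limit along a fixed sequence of compactly supported mollifiers. It vanishes if the ranges are disjoint. By Fatou's lemma, for any fixed $\omega'$ and any Brownian bridge $\omega$,
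\begin{equation}\label{localtime}
\mathbb{E}\,U(\omega,\omega')\leq 2c\int_0^\beta\bigl(4\pi v(\beta-v)/\beta\bigr)^{-1/2}dv=c\sqrt{\pi\beta}.
\end{equation}
The Feynman-Kac formula expresses the kernel of $e^{-\beta H_N}$ on $\R^N$ as
\[
k_\beta(x,x')=\int\exp\Bigl(-\sum_{j<l}U(\omega_j,\omega_l)\Bigr)\prod_jW_{x_j,x_j'}(d\omega_j).
\]
It is continuous and bounded by the free heat kernel. For Dirichlet conditions the legs are confined to $(0,L)$.

Antisymmetry in the particles of one fermionic colour amounts to ordering them and imposing Dirichlet conditions where they meet. This gives the following positive representation of $Z_L(t)$. One sums over the numbers $N_\alpha$ of particles of each colour $\alpha$ with weights $(t\mathbf{z}_{\alpha\alpha})^{N_\alpha}/N_\alpha!$, and integrates over their positions $x_j$. One then sums over the colour preserving permutations $w$ that fix all fermions, and integrates $e^{-U}$ against $\prod_jW_{x_j,x_{w(j)}}$, with legs in $(0,L)$. Here $U$ is the sum of the pair interactions, and $U=\infty$ if two legs of the same fermionic colour collide. We write $\mathbb{P}_L$ for the resulting probability measure on configurations of legs.

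\begin{lem}\label{stable}
For $t>0$ the limit $\pr(t)$ exists in $(0,\infty)$ and is continuous in $t$. Moreover $Z_L(t)\leq e^{L\pr(t)}$.
\end{lem}
\begin{proof}
The positive representation shows that $Z_{L+L'}\geq Z_LZ_{L'}$. Hence $\pr=\sup_LL^{-1}\log Z_L>0$, and $\pr$ is convex in $\log t$. It remains to see that $\pr$ is finite. Let $E>0$ be the lowest Neumann eigenvalue of $H_2$ on $(0,1)^2$. Grouping the particles in pairs and rescaling gives $H_N\geq\lfloor N/2\rfloor E/d$ on $(0,d)^N$ with Neumann conditions, for $d\leq 1$. Averaging this with $H_N\geq-\Delta$ bounds the $N$th term of the Neumann partition function of $(0,d)$ by $(Ct)^Ne^{-\beta\lfloor N/2\rfloor E/2d}$, with $C$ independent of $d$. The sum over $N$ is finite for small $d$, and by Neumann bracketing $Z_L(t)$ is at most its $\lceil L/d\rceil$th power.
\end{proof}

\subsection{The Mayer series}
For $\epsilon>0$ let $Z^\epsilon(t)$ be the power series defined in the same way as $Z_L(t)$, but on the whole line, and with the factor $\prod_j1_{x_j>0}\,e^{-\epsilon x_j}$ inserted in the trace.

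\begin{lem}\label{Mayer}
There exist $b_N\in\Lambda$, depending only on $c$ and $\beta$, such that for every choice of colours and fugacities
\[
\pr(t)=\sum_{N\geq 1}\rho(b_N)t^N\quad\text{for small }t\geq 0,\qquad
\lim_{\epsilon\downarrow 0}\epsilon\log Z^\epsilon(t)=\sum_{N\geq 1}\frac{\rho(b_N)}{N}t^N.
\]
The last limit is taken coefficientwise.
\end{lem}
\begin{proof}
We write the projection on the $S_N$-invariants as an average over $S_N$, and decompose the permutations into cycles as in \cite{Gi}. This turns $Z_L(t)$ into the partition function of a gas of loops in $(0,L)$ with activity measure
\[
\nu=\sum_{k\geq 1}\frac{(-1)^{k-1}\rho(p_k)t^k}{k}\,\nu_k.
\]
Here $\nu_k$ is the translation invariant Wiener measure on closed chains of $k$ legs, weighted by their self-interaction. The Boltzmann factor of two loops lies in $[0,1]$, and it is $1$ if their ranges are disjoint. For small $|t|$, Gaussian estimates give
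\[
\int 1_{\{\omega'\text{ meets the range of }\omega\}}\,e^{1+|\omega'|}\,|\nu|(d\omega')\leq(1+|\omega|)\sum_{k\geq 1}(C|t|)^k\leq 1+|\omega|.
\]
Under this condition \cite[Thm. 1]{U} states that $\log Z_L$ is the absolutely convergent sum of the cluster integrals, and that the clusters containing a given loop $\omega$ have total absolute weight at most $e^{1+|\omega|}$.

The clusters on the line thus carry a translation invariant measure of finite total variation per unit length. The mass per unit length of the clusters with $N$ legs has the form $\rho(b_N)t^N$, with $b_N$ a universal polynomial in the $p_k$. Integrate first over the translates of a cluster of diameter $d$ with starting points $x_1,\ldots,x_N$. This gives a factor $(L-d)_+$ in $\log Z_L$, and a factor $(N\epsilon)^{-1}\exp(-\epsilon\sum_j(x_j-\min_lx_l))$ in $\log Z^\epsilon$. Both claims follow by dominated convergence.
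\end{proof}

\subsection{Gaps}
A point is called covered if it lies in the range of a leg.

\begin{lem}\label{gap}
Let $t$ vary in a compact subset of $(0,\infty)$. There exists $\delta>0$ such that $\mathbb{P}_L([2,L-2]\text{ is covered})\leq e^{-\delta L}$ for all large $L$.
\end{lem}
\begin{proof}
We first discard irregular configurations. Put $X=\sum_\omega(1+|\omega|^{3/2})$, the sum being over the legs. The Cauchy-Schwarz inequality and $e^{-2U}\leq e^{-U}$ give
\[
Z_L(t)\,\mathbb{E}\,e^X\leq Z_L(t^2/t_*)^{1/2}Z_*^{1/2}\qquad(t_*>0),
\]
where $Z_*$ is the positive representation at fugacity $t_*$ with $e^{-U}$ replaced by $e^{2X}$. The function $x\mapsto\int e^{2+2|\omega|^{3/2}}W_{0,x}(d\omega)$ is bounded and integrable. Summing over cycles we get $\log Z_*\leq CL$ for small $t_*$. By Lemma \ref{stable} there is thus a constant $C_0$ with $\mathbb{P}_L(X>C_0L)\leq e^{-L}$.

Take $d\geq 1$, and place $M=\lfloor L/(2d+3)\rfloor$ consecutive open windows of length $2d+3$ in $(0,L)$. The closed middle unit interval of a window is called its cell. A cell is good if at most $k_0$ legs meet its window, and all legs meeting the cell have $|\omega|\leq d$. A leg meets at most $2+|\omega|/(2d+3)$ windows. So if $X\leq C_0L$, at most $3C_0Ld^{-3/2}+3C_0L/k_0$ cells are not good. We fix $d$, and then $k_0$, so that this number is $\leq M/2$ for large $L$.

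Let $\mathcal{O}$ be the set of cells containing an uncovered point. We claim that
\begin{equation}\label{surgery}
\mathbb{P}_L(\mathcal{O}=S,\ J\text{ is good})\leq C_1\,\mathbb{P}_L(\mathcal{O}=S\cup\{J\})
\end{equation}
for every set $S$ of cells and every cell $J\notin S$, with $C_1$ independent of $L,S,J$.

Take a configuration in the event on the left. Delete the fermions whose legs meet $J$. Delete also the bosonic legs that meet $J$, together with the corresponding values of $w$, but keep the positions of all bosons. Call the result the remainder, and let $U_0\leq U$ be its interaction. There are at most $k_0!$ ways to restore $w$, and the closed legs meeting $J$ have bounded total mass. So the integral of $e^{-U}$ over the deleted data is at most $Ce^{-U_0}$.

We now complete the remainder in another way. Choose $x_*\in J$ at distance at least $1/(2k_0+2)$ from the positions of all bosons. In each bosonic colour, equally many legs pass from the left of $x_*$ to its right as from the right to the left, and all these legs were deleted. We can therefore match the free starting points with the free end points of the same colour on the same side of $x_*$. Join matched points by independent Brownian bridges. All these points are within distance $d$ of $J$. Hence the masses of the Wiener measures are bounded below, and with probability at least some $q=q(d,k_0,\beta)>0$ all new legs stay in the window and avoid $x_*$. In that event they interact only with each other and with the at most $k_0$ old legs meeting the window. By \eqref{localtime} and Markov's inequality, the sum of these interactions is below a constant outside an event of probability $q/2$. So the new completions have total weight at least $C^{-1}e^{-U_0}$.

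All changes took place inside the window, so the new configurations have $\mathcal{O}=S\cup\{J\}$. At most $k_0$ of their legs meet the window, so each of them arises from at most $2^{k_0}$ remainders. This proves \eqref{surgery}.

Put $P_k=\mathbb{P}_L(\#\mathcal{O}=k)$. Summing \eqref{surgery} over $S$ and $J$ gives
\[
(M/2-k)(P_k-e^{-L})\leq C_1(k+1)P_{k+1},\qquad k<M/2.
\]
Thus $P_k\leq e^{-L}+\frac12P_{k+1}$ for $k\leq\delta'M$, with $\delta'>0$ depending only on $C_1$. It follows that $P_0\leq 2e^{-L}+2^{-\delta'M}$. This proves the lemma, since all cells lie in $[2,L-2]$.
\end{proof}

\begin{prop}\label{analytic}
The function $\pr$ is real analytic on $(0,\infty)$.
\end{prop}
\begin{proof}
The covered set is a disjoint union of intervals, and the weight of a configuration factorizes over them. Let $\mathcal{C}_t(dx)$ be the weight, per unit length of translation, of the nonempty configurations that cover a single interval, of length in $dx$. It is a power series in $t$ with nonnegative coefficients, and
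\[
Z_L(t)=\sum_{k\geq 0}\frac1{k!}\int(L-x_1-\cdots-x_k)_+^k\prod_{j=1}^k\mathcal{C}_t(dx_j).
\]
With $\widehat{\mathcal{C}}(t,v)=\int e^{-vx}\mathcal{C}_t(dx)$ we get $\int_0^\infty e^{-vL}Z_L(t)dL=\sum_k\widehat{\mathcal{C}}(t,v)^kv^{-k-1}$ for $v>0$. Hence $\widehat{\mathcal{C}}(t,v)<v$ for $v>\pr(t)$, and $\widehat{\mathcal{C}}(t,v)\geq v$ for $0<v<\pr(t)$.

Lemmas \ref{stable} and \ref{gap} give $\mathcal{C}_t([L-2,L-1])\leq e^{(\pr(t)-\delta)L}$ for large $L$, locally uniformly in $t$. Given $t_0>0$, choose $t_1>t_0$ so close to $t_0$ that $\pr(t_1)<\pr(t_0)+\delta/2$. Then $\widehat{\mathcal{C}}$ is holomorphic for $|t|<t_1$ and $\operatorname{Re}v>\pr(t_0)-\delta/2$. So for $t$ near $t_0$, the number $v=\pr(t)$ is a zero of $v-\widehat{\mathcal{C}}(t,v)$. The $v$-derivative of this function is $\geq 1$, and the implicit function theorem applies.
\end{proof}

\section{The Hecke algebra and the Mayer series}\label{secH}

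\subsection{Propagation of plane waves}
Let $s_j\in S_N$ be the simple transpositions. On functions of $\lambda=(\lambda_1,\ldots,\lambda_N)$ consider the operators
\[
R_j=s_j-\frac{\I c}{\lambda_j-\lambda_{j+1}}(1-s_j),\qquad 1\leq j<N.
\]
Together with multiplication by the $\lambda_j$ they give the polynomial representation of the degenerate affine Hecke algebra, cf. \cite[\S4.3]{EOS}. In particular $s_j\mapsto R_j$ extends to a representation $w\mapsto R_w$ of $S_N$, which commutes with multiplication by symmetric functions. On plane waves $R_j$ acts as an integral-reflection operator,
\begin{equation}\label{ir}
R_je^{\I\lambda\cdot x}=e^{\I\lambda\cdot s_jx}+c\int_0^{x_j-x_{j+1}}e^{\I\lambda\cdot(x-v\alpha_j)}dv,
\end{equation}
where $\alpha_j$ is the simple root with $\alpha_j\cdot x=x_j-x_{j+1}$.

Let $C_+=\{x_1>\cdots>x_N\}$. We propagate the plane wave from $C_+$ as in \cite{GS,G} and \cite[\S4.4]{EOS}, by setting
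\[
E(\lambda;wx)=R_we^{\I\lambda\cdot x},\qquad x\in\overline{C_+},\ w\in S_N.
\]
By \eqref{ir} this defines a continuous function of $x\in\R^N$, and
\begin{equation}\label{equivariance}
E(\lambda;wx)=R_wE(\lambda;x),\qquad x\in\R^N,\ w\in S_N.
\end{equation}
It also follows from \eqref{ir} that $(\partial_j-\partial_{j+1})E$ jumps by $2cE$ across the $j$th wall of $C_+$. By \eqref{equivariance} the corresponding condition holds at all walls. Thus $H_NE=\lambda^2E$ weakly, where $\lambda^2=\sum_j\lambda_j^2$. Iterating \eqref{ir} gives
\begin{equation}\label{measure}
E(\lambda;x)=e^{\I\lambda\cdot x}+\int e^{\I\lambda\cdot v}\nu_x(dv),
\end{equation}
where $\nu_x$ is a signed measure without atoms on the convex hull of $S_Nx$, whose total variation is bounded by a polynomial in $|x|$. Finally we put
\[
\mathbf{c}(\lambda)=\prod_{j<k}\Bigl(1+\frac{\I c}{\lambda_j-\lambda_k}\Bigr).
\]

\begin{prop}\label{heat}
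The heat kernel on $\R^N$ is
\[
k_\beta(x,x')=\int_{\R^N}e^{-\beta\lambda^2}E(\lambda;x)E(\lambda;-x')\frac{d\lambda}{(2\pi)^N\mathbf{c}(\lambda)}.
\]
\end{prop}
\begin{proof}
Denote the right hand side by $\tilde k_\beta(x,x')$. It is invariant under $(x,x')\mapsto(-x',-x)$. With $u=\lambda_j-\lambda_{j+1}$ we have $R_j=(1+\I c/u)s_j-\I c/u$, and $(1+\I c/u)/\mathbf{c}$ is $s_j$-invariant. So the involution $R_j$ is symmetric for the bilinear form $\int FG\,d\lambda/\mathbf{c}$. By \eqref{equivariance}, $\tilde k_\beta$ is therefore invariant under the diagonal action of $S_N$.

Let $\Gamma$ be the cone spanned by the $\alpha_j$, and $x^-$ the increasing rearrangement of $x$. We have $u/(u+\I c)=1-c\int_0^\infty e^{(\I u-c)v}dv$. Together with \eqref{measure} this gives $E(\lambda;x)/\mathbf{c}(\lambda)=\int e^{\I\lambda\cdot v}\tilde\nu_x(dv)$, where $\tilde\nu_x$ is supported in $x^-+\Gamma$ and $\tilde\nu_x-\delta_x$ has no atoms. For $x'\in-C_+$ we have $E(\lambda;-x')=e^{-\I\lambda\cdot x'}$, so that $\tilde k_\beta(x,\cdot)$ is there the convolution of $\tilde\nu_x$ with a Gaussian.

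Let $\beta\downarrow 0$. On the set where both $x$ and $x'$ have distinct coordinates, $\tilde k_\beta\,dx\,dx'$ converges vaguely to an $S_N$-invariant measure, which equals $dx\,\tilde\nu_x(dx')$ for $x'\in-C_+$. On its support $(x')^--x^-\in\Gamma$. The symmetry $(x,x')\mapsto(-x',-x)$ shows that also $x^--(x')^-\in\Gamma$. Hence $(x')^-=x^-$ on the support. So for almost all $x$ the restriction of $\tilde\nu_x$ to $-C_+$ is carried by a single point, and only $\delta_x$ contributes to it. The limit is thus $dx\,\delta_x(dx')$.

Let $\phi$ be smooth with compact support off the walls. Then $\tilde\phi(\lambda)=\int E(\lambda;-x')\phi(x')dx'$ is a Schwartz function, and we have shown that
\[
\phi(x)=\int E(\lambda;x)\tilde\phi(\lambda)\frac{d\lambda}{(2\pi)^N\mathbf{c}(\lambda)}.
\]
For real $\lambda$ we have $\int k_\beta(x,x')E(\lambda;x')dx'=e^{-\beta\lambda^2}E(\lambda;x)$. Indeed, a smooth radial cutoff of $E$ lies in the domain of $H_N$, and the cutoff can be removed in Duhamel's formula because $k_\beta$ has Gaussian decay while $E$ and $\nabla E$ grow polynomially. Applying $e^{-\beta H_N}$ to the last display now gives $k_\beta=\tilde k_\beta$.
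\end{proof}

\subsection{The Cauchy identity}
For $\lambda\in(\R+\I\epsilon)^N$ and $\mu\in\R^N$ write $g_{jk}=\I/(\lambda_j-\mu_k)$ and $\tilde g_{jk}=1+cg_{jk}$.

\begin{prop}\label{Cauchy}
We have
\[
\int_{(0,\infty)^N}E(\lambda;x)E(\mu;-x)\,dx=G_N(\lambda;\mu):=\prod_jg_{jj}\prod_{j<k}\tilde g_{jk}.
\]
\end{prop}
\begin{proof}
The integral converges by \eqref{measure}. We use induction on $N$, the case $N=1$ being clear. Translation along $(1,\ldots,1)$ shows that the integral equals $\sum_jB_j/\sum_jg_{jj}^{-1}$, where $B_j$ is the integral over the face $x_j=0$. It suffices to show that $B_j=G_N/g_{jj}$.

A point of this face can be written as $s_j\cdots s_{N-1}(x',0)=s_{j-1}\cdots s_1(0,x')$ with $x'\in(0,\infty)^{N-1}$. We have
\[
E(\lambda;(x',0))=E(\lambda_1,\ldots,\lambda_{N-1};x'),\qquad E(\mu;(0,-x'))=E(\mu_2,\ldots,\mu_N;-x').
\]
By \eqref{equivariance} and the induction hypothesis,
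$B_j=R^\lambda_j\cdots R^\lambda_{N-1}R^\mu_{j-1}\cdots R^\mu_1F_{1,N}$. Here the superscript indicates the variable acted on, and
\[
F_{a,b}=\prod_{k\notin[a,b]}g_{kk}\prod_{a\leq k<b}\frac{g_{k,k+1}}{\tilde g_{k,k+1}}\prod_{k<l}\tilde g_{kl},\qquad a\leq b.
\]
Let $a<b$. Then $F_{a,b}/g_{a,a+1}$ is symmetric in $\mu_a,\mu_{a+1}$, and $F_{a,b}/g_{b-1,b}$ is symmetric in $\lambda_{b-1},\lambda_b$. One checks directly that
\[
R_a^\mu g_{a,a+1}=g_{aa}\tilde g_{a,a+1},\qquad R_{b-1}^\lambda g_{b-1,b}=g_{bb}\tilde g_{b-1,b}.
\]
Hence $R_a^\mu F_{a,b}=F_{a+1,b}$ and $R^\lambda_{b-1}F_{a,b}=F_{a,b-1}$. We conclude that $B_j=F_{j,j}=G_N/g_{jj}$.
\end{proof}

\begin{rema}
The support argument for Proposition \ref{heat} follows the proof of the Plancherel formula by Heckman and Opdam \cite{HO}. Proposition \ref{Cauchy} is a degenerate analogue of the Cauchy identity of Mimachi and Noumi \cite{MN} for nonsymmetric Macdonald polynomials.
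\end{rema}

\subsection{Fermionic spin modules}
In the rest of this section we consider an auxiliary gas with $r$ fermionic colours, of fugacities $\xi_1,\ldots,\xi_r$, and without bosons. For this gas $\rho$ is evaluation at $\xi$. Put $V_\epsilon(u)=c/((u+\I c)(u+\I\epsilon))$.

\begin{cor}\label{exact}
The coefficient of $\prod_a(t\xi_a)^{N_a}/N_a!$ in $Z^\epsilon(t)$ is
\[
\int_{\R^N}\prod_{a=1}^r\det\Bigl(\frac{1}{\epsilon-\I(\mu^a_j-\mu^a_k)}\Bigr)_{j,k=1}^{N_a}\prod_{a<b}\prod_{j,k}\bigl(1+\epsilon V_\epsilon(\mu_j^a-\mu_k^b)\bigr)\frac{e^{-\beta\mu^2}d\mu}{(2\pi)^N},
\]
where $\mu=(\mu^1,\ldots,\mu^r)$ with $\mu^a\in\R^{N_a}$.
\end{cor}
\begin{proof}
The coefficient is $\sum_w\sgn(w)\int_{(0,\infty)^N}e^{-\epsilon\sum x_j}k_\beta(wx,x)dx$, with $w$ running over $\prod_aS_{N_a}$. By \eqref{equivariance} and Propositions \ref{heat} and \ref{Cauchy} it equals
\[
\int_{\R^N}\sum_w\sgn(w)R_w^\lambda G_N(\lambda;\mu)\Big|_{\lambda_j=\mu_j+\I\epsilon}\,\frac{e^{-\beta\mu^2}d\mu}{(2\pi)^N\mathbf{c}(\mu)}.
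\]
The product of the $\tilde g_{jk}$ that join different colours commutes with these $R_w$. Each such $\tilde g_{jk}$ combines with the matching factor of $1/\mathbf{c}$ to
\[
\frac{u+\I\epsilon+\I c}{u+\I\epsilon}\cdot\frac{u}{u+\I c}=1+\epsilon V_\epsilon(u),\qquad u=\mu_j-\mu_k.
\]

It remains to treat a single colour. Put $\mathcal{A}=\sum_w\sgn(w)R_w$. We have $2\mathcal{A}=\mathcal{A}(1-R_j)$ and $1-R_j=(1+\I c/(\lambda_j-\lambda_{j+1}))(1-s_j)$, so $\mathcal{A}s_j=-\mathcal{A}$. Comparing the coefficients of the longest permutation gives $\mathcal{A}=\mathbf{c}(\lambda)\sum_w\sgn(w)w$. Thus
\[
\mathcal{A}G_N=\mathbf{c}(\lambda)\det\Bigl(g_{jk}\prod_{l>k}\tilde g_{jl}\Bigr)_{j,k}=\mathbf{c}(\lambda)\mathbf{c}(\mu)\det(g_{jk}),
\]
where the last step uses partial fractions in $\lambda_j$ and column operations. At $\lambda_j=\mu_j+\I\epsilon$, one factor $\mathbf{c}(\mu)$ is left after division by $\mathbf{c}(\mu)$. The rest of the integrand is symmetric, so we may replace this factor by its average over the symmetric group. The average has no poles and tends to $1$ at infinity in generic directions, so it is $1$.
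\end{proof}

\subsection{Summation over trees}
\begin{prop}\label{trees}
Let $\ell_1,\ldots,\ell_r\in t\cW[[t]]$ be the unique solution of
\begin{equation}\label{NLIE}
e^{\ell_a}=1+t\xi_af\exp\Bigl(\sum_{b>a}\bigl((\ell_b^+)^{[2]}-\ell_b^+\bigr)+\sum_{b<a}\bigl((\ell_b^-)^{[-2]}-\ell_b^-\bigr)\Bigr).
\end{equation}
Then $\sum_Nb_N(\xi)t^N=\frac1{2\pi}\sum_a\int_\R\ell_a(u)du$ as formal power series.
\end{prop}
\begin{proof}
The system \eqref{NLIE} determines the coefficients of the $\ell_a$ recursively, and they have Gaussian decay in horizontal strips. In Corollary \ref{exact} we move the variables of colour $a$ together to the line $\R-\I a$. No poles are crossed, and on the new contours $V_\epsilon$ converges to $V_0$ uniformly with all derivatives.

Expand the determinants into cycles, and the product into sets of edges with weights $\epsilon V_\epsilon$. By the exponential formula $\log Z^\epsilon$ is the sum over the connected structures. A cycle of colour $a$ and length $k$ has weight $(-1)^{k-1}(t\xi_a)^k/k$. For a Schwartz function $\phi$ on $\R^k$ we have, with indices modulo $k$,
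\begin{equation}\label{cycle}
\lim_{\epsilon\downarrow 0}\epsilon\int\frac{\phi(\mu)}{\prod_j(\epsilon-\I(\mu_j-\mu_{j+1}))}\frac{d\mu}{(2\pi)^k}=\frac1k\int\phi(u,\ldots,u)\frac{du}{2\pi}.
\end{equation}
Indeed, the integral on the left is $\int_{(0,\infty)^k}e^{-\epsilon\sum x_j}\psi(x)dx$, where
\[
\psi(x)=\int\phi(\mu)e^{\I\sum_jx_j(\mu_j-\mu_{j+1})}\frac{d\mu}{(2\pi)^k}
\]
is invariant under translation along $(1,\ldots,1)$ and decays rapidly in the other directions. So the limit is $k^{-1}\int\psi(0,x_2,\ldots,x_k)dx_2\cdots dx_k$, and Fourier inversion gives \eqref{cycle}.

Since \eqref{cycle} is a convergence of tempered distributions, it can be applied to several cycles at once, and to test functions that converge in the Schwartz topology. A connected structure with $v$ cycles and $e$ edges is therefore $O(\epsilon^{e-v})$. Only trees, for which $e=v-1$, contribute to $\lim\epsilon\log Z^\epsilon$. An edge can be attached to two cycles of lengths $k,k'$ in $kk'$ ways. Hence $\lim\epsilon\log Z^\epsilon$ is the exponential generating function of trees with vertices $(a,k,u)$, $u\in\R-\I a$, and with weights
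\[
\frac{(-1)^{k-1}(t\xi_af(u))^k}{k^2}\frac{du}{2\pi}\quad\text{per vertex},\qquad kk'V_{aa'}(u,u')\quad\text{per edge}.
\]
Here $V_{aa'}(u,u')=V_{a'a}(u',u)=V_0(u-u')$ for $a<a'$, and $V_{aa}=0$.

By Lemma \ref{Mayer} we have to apply $t\,d/dt$, which selects a root and multiplies its weight by its length $k$. Let $\tilde\ell_a(u)du/2\pi$ be the resulting sum over the trees with a root of colour $a$ at $u$. Removing the root gives
\[
\tilde\ell_a(u)=\sum_{k\geq 1}\frac{(-1)^{k-1}}{k}(t\xi_af(u))^k\exp\Bigl(k\sum_b\int_{\R-\I b}V_{ab}(u,u')\tilde\ell_b(u')\frac{du'}{2\pi}\Bigr).
\]
Now $V_0(u)=\int_0^\infty(e^{-cx}-1)e^{\I ux}dx$ for $\operatorname{Im}u>0$. By induction on the order in $t$, this recursion is the same as \eqref{NLIE}. So $\tilde\ell_a=\ell_a$, and the contours can be moved back to $\R$.
\end{proof}

\begin{rema}
{\bf (i)} The reduction to trees is modelled on the Nekrasov-Shatashvili limit of instanton integrals \cite{NS,MY}. A slowly varying linear ramp, like our factor $e^{-\epsilon x}$, was used by Spohn \cite{Sp} for the classical Toda chain.\\
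{\bf (ii)} For two components, finite systems like \eqref{NLIE} were obtained nonrigorously from the quantum transfer matrix \cite{KP,PK}. We use \eqref{NLIE} only for formal series.
\end{rema}

\section{The equation of state}\label{secE}

\subsection{A formal solution with values in symmetric functions}
Let $\zeta$ be an indeterminate, and write $[\zeta^k]$ for the coefficient of $\zeta^k$.

\begin{lem}\label{RH}
There exist $q_\pm\in 1+t\zeta(\Lambda\otimes\cW^\pm)[\zeta][[t]]$ such that
\[
\sum_kh_{k-j-1}\,[\zeta^k]\bigl(q_+^{[j]}q_-^{[-j]}\bigr)=\delta_{j,0}\,tf\qquad\forall\,j\geq 0.
\]
\end{lem}
\begin{proof}
Suppose the coefficients of order $<N$ in $t$ have been found, and let $q_{\pm,k}$ be the coefficient of $t^N\zeta^k$. The $j$th equation prescribes $\sum_{k>j}h_{k-j-1}(q_{+,k}^{[j]}+q_{-,k}^{[-j]})$ as an element of $\Lambda\otimes\cW$, and this element is zero for large $j$. Since $\cW=\cW^+\oplus\cW^-$, we can solve for $q_{\pm,j+1}$ by downward induction on $j$.
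\end{proof}

For variables $v_1,\ldots,v_b$ put
\[
Q_\pm(v_1,\ldots,v_b)=\frac{\det\bigl(v_i^{b-k}q_\pm(v_i)^{[\pm(2k-2)]}\bigr)_{i,k=1}^b}{\det(v_i^{b-k})_{i,k=1}^b}.
\]
Each coefficient of $t^N$ is a symmetric polynomial in the $v_i$, of degree bounded independently of $b$. Since $q_\pm(0)=1$, setting $v_b=0$ gives the same expression in $b-1$ variables. We may thus regard the coefficients of $Q_\pm$ as symmetric functions of $v$ with values in $\Lambda\otimes(\C\oplus\cW^\pm)$. Let $\Pi_{a,s}$ be the $\Lambda\otimes(\C\oplus\cW)$-linear map that sends $\sch_\nu(v)$ to $\sch_{(s^a,\nu)}\in\Lambda$ for each partition $\nu$. We define
\begin{equation}\label{Tdef}
\mathsf{T}_{a,s}=\Pi_{a,s}\bigl(Q_+^{[a+s]}Q_-^{[-a-s]}\bigr)\in\sch_{(s^a)}+t(\Lambda\otimes\cW)[[t]],\qquad a,s\geq 0,
\end{equation}
and $\mathsf{L}=\log\mathsf{T}_{0,0}$.

\begin{prop}\label{formal}
For $a,s\geq 1$ the following hold.
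\begin{enumerate}
\item[{\bf (i)}] $\mathsf{T}_{a,s}^{[1]}\mathsf{T}_{a,s}^{[-1]}=\mathsf{T}_{a,s-1}\mathsf{T}_{a,s+1}+\mathsf{T}_{a-1,s}\mathsf{T}_{a+1,s}$.
\item[{\bf (ii)}] $\mathsf{T}_{a,0}=1$, $\mathsf{T}_{0,s}=\exp(K_s*\mathsf{L})$ and $e^{\mathsf{L}}=1+tf\mathsf{T}_{1,1}$.
\item[{\bf (iii)}] $\frac1{2\pi}\int_\R\mathsf{L}(u)du=\sum_Nb_Nt^N$.
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to verify each identity after evaluating $\Lambda$ at distinct positive numbers $\xi_1,\ldots,\xi_r$, for all large $r$. Put $e=\xi_1\cdots\xi_r$ and $\kappa_i=\prod_{i'\neq i}(\xi_i-\xi_{i'})^{-1}$. Then $\sum_i\kappa_i\xi_i^k$ equals $h_{k-r+1}(\xi)$ for $k\geq 0$, and $(-1)^{r-1}/e$ for $k=-1$. Define
\[
F_j=\sum_i\kappa_i\,\xi_i^{r-2-j}q_+(\xi_i)^{[j]}q_-(\xi_i)^{[-j]},\qquad D_{b,j}=\det\bigl(F_{j+k+l-2}^{[k-l]}\bigr)_{k,l=1}^b.
\]
Lemma \ref{RH} gives
\begin{equation}\label{Fvalues}
F_0=tf,\qquad F_1=\cdots=F_{r-2}=0,\qquad F_{r-1}=(-1)^{r-1}/e.
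\end{equation}

Let $0\leq a\leq r$, $s\geq 0$ and $b=r-a$. For $J\subseteq\{1,\ldots,r\}$ write $\xi_J=(\xi_i)_{i\in J}$. Laplace expansion of the bialternant formula gives
\[
\sch_{(s^a,\nu)}(\xi)=\sum_{\#J=b}\frac{\prod_{i'\notin J}\xi_{i'}^{s+b}}{\prod_{i'\notin J,\,i\in J}(\xi_{i'}-\xi_i)}\,\sch_\nu(\xi_J),
\]
both sides being zero if $\nu$ has more than $b$ parts. On the other hand, the $(k,l)$-entry of $D_{b,j}$ is $\sum_i\kappa_i\xi_i^{r-j-k-l}q_+(\xi_i)^{[j+2k-2]}q_-(\xi_i)^{[-j-2l+2]}$. By the Cauchy-Binet formula,
\[
D_{b,j}=(-1)^{b(b-1)/2}\sum_{\#J=b}\frac{\prod_{i\in J}\xi_i^{r-j-2b}}{\prod_{i'\notin J,\,i\in J}(\xi_i-\xi_{i'})}\,Q_+(\xi_J)^{[j]}Q_-(\xi_J)^{[-j]}.
\]
Comparing the two formulas we find
\begin{equation}\label{TD}
\mathsf{T}_{a,s}=\varepsilon_b\,e^{s+b}D_{b,a+s},\qquad\varepsilon_b=(-1)^{b(b-1)/2+b(r-b)}.
\end{equation}

{\bf (i)} The Desnanot-Jacobi identity reads
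\[
D_{b+1,j-1}D_{b-1,j+1}=D_{b,j-1}D_{b,j+1}-D_{b,j}^{[1]}D_{b,j}^{[-1]}.
\]
Now use \eqref{TD} and $\varepsilon_{b+1}\varepsilon_{b-1}=-1$.

{\bf (ii)} By \eqref{Fvalues}, for $a\geq 1$ the matrix of $D_{b,a}$ vanishes above the antidiagonal and equals $(-1)^{r-1}/e$ on it. This gives $\mathsf{T}_{a,0}=1$. For $a=0$ there is one further entry $tf$, in position $(1,1)$, with cofactor $D_{r-1,2}$. Since $\varepsilon_r=\varepsilon_{r-1}$ we obtain $\mathsf{T}_{0,0}=1+tf\mathsf{T}_{1,1}$. Finally $\mathsf{T}_{0,s}=Q_+(\xi)^{[s]}Q_-(\xi)^{[-s]}$ for $s\geq 0$. Hence $\mathsf{L}^\pm=\log Q_\pm(\xi)$, and \eqref{Fourier} gives $\mathsf{T}_{0,s}=\exp(K_s*\mathsf{L})$.

{\bf (iii)} Put $A_a=Q_+(\xi_{a+1},\ldots,\xi_r)$ and $B_a=Q_-(\xi_1,\ldots,\xi_a)$, so that $A_r=B_0=1$. We claim that
\begin{equation}\label{QQ}
A_{a-1}B_a=A_aB_{a-1}+t\xi_af\,A_a^{[2]}B_{a-1}^{[-2]},\qquad 1\leq a\leq r.
\end{equation}
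Let $d=r-a+1$. Consider the $d\times r$ matrix $X$ and the $r\times a$ matrix $Y$ with entries
\[
X_{ki}=\xi_i^{-k}q_+(\xi_i)^{[2k-2]},\qquad Y_{il}=\kappa_i\,\xi_i^{r-l}q_-(\xi_i)^{[2-2l]}.
\]
Then $(XY)_{kl}=F_{k+l-2}^{[k-l]}$, which by \eqref{Fvalues} vanishes except at $(1,1)$ and $(d,a)$. Let $x_i$ be the determinant formed by the columns $i,a+1,\ldots,r$ of $X$, and $x_i'$ the one formed by the rows $i,1,\ldots,a-1$ of $Y$. We have $x_ix_i'=0$ for $i\neq a$. Expanding both determinants in $\sum_ix_ix_i'$ gives
\[
x_ax_a'=tf\,X^{(1)}Y^{(1)}+e^{-1}X^{(d)}Y^{(a)}.
\]
Here $X^{(k)}$ is the minor of $X$ on the columns $a+1,\ldots,r$ with row $k$ omitted, and $Y^{(l)}$ is the minor of $Y$ on the rows $1,\ldots,a-1$ with column $l$ omitted. Up to nonzero constants, $x_a$, $x_a'$, $X^{(d)}$ and $Y^{(a)}$ are $A_{a-1}$, $B_a$, $A_a$ and $B_{a-1}$. Furthermore
\[
X^{(1)}Y^{(1)}=\xi_ae^{-1}(X^{(d)})^{[2]}(Y^{(a)})^{[-2]}.
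\]
Dividing by the value at $t=0$ yields \eqref{QQ}.

By \eqref{QQ}, the series $\ell_a$ with $\ell_a^+=\log(A_{a-1}/A_a)$ and $\ell_a^-=\log(B_a/B_{a-1})$ solve \eqref{NLIE}. Their sum is $\log(A_0B_r)=\mathsf{L}$, so Proposition \ref{trees} completes the proof.
\end{proof}

\begin{rema}
Determinant solutions of the Hirota equation {\bf (i)} are well known, see \cite{KLWZ}, and see \cite{KSZ} for the hook. The idea of building them from functions analytic in opposite half planes is taken from \cite{GKV}.
\end{rema}

\subsection{The pressure}
\begin{thm}[Thermodynamic Bethe ansatz]\label{main}
Let $c,\beta>0$ and $n+m\geq 1$, and let $z_1,\ldots,z_n,y_1,\ldots,y_m$ be arbitrary positive fugacities. The TBA equations of Definition \ref{TBAdef} with $t=1$ have a unique solution, and the pressure of the gas with $n$ fermionic and $m$ bosonic components is
\[
\lim_{L\to\infty}\frac{\log Z_L(1)}{\beta L}=\frac1{2\pi\beta}\int_\R\log\bigl(1+e^{-\beta u^2}T_{1,1}(u)\bigr)du.
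\]
\end{thm}
\begin{proof}
Existence and uniqueness are part of Proposition \ref{TBAprop}. By \eqref{Tdef} the coefficient of $t^N$ in $\mathsf{T}_{a,s}$ is a finite sum of terms
\[
\psi\,\sch_{(s^a,\nu)}\,\phi_+^{[a+s]}\phi_-^{[-a-s]},\qquad\psi\in\Lambda,\quad\phi_\pm\in\C\oplus\cW^\pm,
\]
in which the data $(\psi,\nu,\phi_\pm)$ do not depend on $(a,s)$. We apply $\rho$. By Lemma \ref{Pieri} this coefficient becomes bounded on $\R$ by $C_N\chi_{a,s}$, for all $a,s\geq 1$. Hence $\rho(\mathsf{T}_{a,s})$ vanishes off the hook, and
\[
\hat\tau_\circ=\rho(\mathsf{L}),\qquad\hat\tau_{a,s}=\log\bigl(\rho(\mathsf{T}_{a,s})/\chi_{a,s}\bigr)\quad((a,s)\in\mathbb{H})
\]
defines a formal series $\hat\tau\in t\cB[[t]]$. By Proposition \ref{formal}{\bf (i)}, {\bf (ii)} and \eqref{Fourier} it satisfies $\hat\tau=\Phi_t(\hat\tau)$.

The Taylor series of $\tau(t)$ at $t=0$ satisfies the same equation. If the two series were different, the first nonzero coefficient of their difference would be fixed by the derivative of $\Phi_0$ at $0$. This contradicts Lemma \ref{maxprinciple}.

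By Proposition \ref{formal}{\bf (iii)} the Taylor series of $\frac1{2\pi}\int\ell$ is therefore $\sum_N\rho(b_N)t^N$. By Lemma \ref{Mayer} we get $\pr(t)=\frac1{2\pi}\int\ell$ for small $t>0$. Both sides are real analytic on $(0,\infty)$ by Propositions \ref{TBAprop} and \ref{analytic}, so they agree at $t=1$.
\end{proof}

\subsection{Special cases}\label{special}
On the two outer edges of the hook the TBA equations are linear. Their solution is $\tau_{n,m+k}=K_k*\tau_{n,m}$ if $n\geq 1$, and $\tau_{n+k,m}=K_k*\tau_{n,m}$ if $m\geq 1$, for all $k\geq 1$. It is the only bounded one, by the argument of Lemma \ref{maxprinciple} with the weight $\sqrt k$.

\begin{proof}[Proof of Theorem \ref{introTHM}]
Take $(n,m)=(2,0)$ and $z_{1,2}=e^{\beta(\mu\pm h)}$. Then $T_{2,s}=e^{2s\beta\mu}$ and $\eta_s^0=\chi_{1,s-1}\chi_{1,s+1}/\chi_{2,s}$. Given a solution of \eqref{TBA} with $t=1$, put
\begin{equation}\label{eta}
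e^{-\beta\kappa}=fT_{1,1},\qquad\eta_s=\frac{T_{1,s-1}T_{1,s+1}}{T_{0,s}T_{2,s}}.
\end{equation}
The equations \eqref{TBA} become
\begin{equation}\label{Teta}
\log T_{1,s}=s\beta\mu+\sigma*K_s*\ell+\sigma*\log(1+\eta_s),\qquad s\geq 1.
\end{equation}
Substituting this in \eqref{eta} and using $\sigma*(K_{s-1}+K_{s+1})=K_s$ gives \eqref{LT}. Conversely, given a solution of \eqref{LT}, define $T_{1,s}$ by \eqref{Teta}. The same computation gives \eqref{eta}, and hence \eqref{TBA}. The two boundedness conditions correspond by \eqref{Qsystem}. Now apply Theorem \ref{main}.
\end{proof}

\begin{rema}
{\bf (i)} For $(n,m)=(0,1)$ we have $T_{1,1}=y_1e^{K_2*\ell}$, so that $\ell=\log(1+y_1fe^{K_2*\ell})$. This is the Yang-Yang equation \cite{YY,DLP}.\\
{\bf (ii)} For the Bose-Fermi mixture $(n,m)=(1,1)$ the first line of \eqref{TBA} reduces to the single equation $\log T_{1,1}=K_1*\log(z_1+y_1e^{K_1*\ell})$.\\
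{\bf (iii)} For the Bose gas $(n,m)=(0,2)$ with $y_{1,2}=e^{\beta(\mu\pm h)}$, put $\eta_a=T_{a-1,1}T_{a+1,1}/T_{a,2}$. One obtains \eqref{LT} with $K_3$ instead of $K_1$ in the first line, and with $+\sigma*\ell$ instead of $-\sigma*\ell$ in the second. This is the partially decoupled form of the equations of \cite{GLYZ}.
\end{rema}

\end{document}
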